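\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\dom}{\mathscr O}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}-\arabic{equation}}

\begin{document}

\title[Renormalization of Parabolic Boundary Value Problems]{Renormalization of Parabolic Boundary Value Problems with Interior and Boundary Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study parabolic systems of order $2m$ on smooth bounded domains under general boundary conditions of Lopatinskii-Shapiro type. Both the equation and the boundary conditions may contain polynomial nonlinearities and additive or multiplicative noise. The main result states that, under power counting conditions which reach arbitrarily close to criticality, the solutions of the regularized problems converge locally in time once deterministic local counterterms are added. The interior counterterms depend neither on the domain nor on the boundary conditions: every divergence caused by the boundary is removed by lower order terms in the boundary conditions. The proof rests on a finite range decomposition of the Green and Poisson operators and a Taylor expansion of boundary layers.
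\end{abstract}

\maketitle

\section{Introduction}

Powers of the distance to the boundary are the standard weights for admitting rough boundary data in parabolic problems. Hummel and Lindemulder \cite{HL} used them to prove maximal regularity for systems of order $2m$ under general Lopatinskii-Shapiro conditions; see \cite{DR,LLRV} for recent developments. Two applications motivate this theory: nonlinear boundary conditions and noise on the boundary. The study of the latter goes back to \cite{DPZ} and was continued in, among others, \cite{AB,BGPR,GP,SV}. Multiplicative boundary noise for general parabolic problems is named as a further goal in \cite[Section~6.3]{HL}.

Here we treat both applications together, for noise so rough that no choice of weight suffices. We consider
\begin{equation}\label{eq:problem}
\begin{array}{rlll}
\partial_tu+\mathcal Au&=F_0(u,\xi)+g_0&\text{on }(0,T)\times\dom,\\
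\mathcal B_iu&=F_i(u,\xi)+g_i&\text{on }(0,T)\times\partial\dom,&i=1,\dots,me,\\
u(0)&=u_0&\text{on }\dom.
\end{array}
\end{equation}
The domain $\dom\subset\R^n$ is smooth and bounded, $u$ takes values in $\R^e$, and $(\mathcal A,\mathcal B_i)$ is a parabolic boundary value system of order $2m$. The $F_i$ are polynomials in $u$ and its derivatives, and are affine in a family $\xi$ of interior and boundary noises.

The difficulty is already visible in the example
\begin{equation}\label{eq:example}
\partial_tu-\Delta u=-u^3\ \text{ in }\dom\subset\R^2,\qquad \partial_{\mathbf n}u=\xi\ \text{ on }\partial\dom,
\end{equation}
with space-time white noise $\xi$. The solution of the linear problem has size $d^{-1/2}$ at distance $d$ from the boundary, so it belongs to many weighted spaces. But its cube is not integrable up to the boundary, where the Neumann Green function does not vanish. Thus even the first Picard iterate is not given by an absolutely convergent integral.

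Without a boundary, problems of this kind are understood: subcritical equations can be renormalized by local counterterms. This was proved with regularity structures \cite{H,BHZ,CH,BCCH} and, for polynomial nonlinearities, with flow equations \cite{Du}. For manifolds and variable coefficients see \cite{HS,BSS}. With a boundary, the closest results are those of Gerencs\'er and Hairer. In \cite{GH1} they developed an analytic framework and applied it to the KPZ equation and the planar parabolic Anderson model. In \cite{GH2} they treated the $\Phi^4_3$ equation and the parabolic Anderson model on a cube, and showed that Neumann and Robin conditions need a divergent renormalization of their own. The stochastic estimates there are carried out equation by equation. In perturbative field theory, Symanzik \cite{Sy} argued that surface counterterms always suffice, and \cite{BK} studies the $\phi^4_4$ model on a half-space order by order. We know of no general renormalization theorem for stochastic equations with boundary conditions.

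Our main result, Theorem~\ref{thm:main}, is such a theorem. It covers every Lopatinskii-Shapiro system, with no restriction on the order, the dimension or the number of divergent terms. It provides deterministic polynomials $C_i^J(u)$ of lower order such that the solutions of \eqref{eq:problem}, with $\xi$ regularized at scale $2^{-J}$ and $F_i$ replaced by $F_i+C_i^J$, converge as $J\to\infty$. The interior counterterm $C_0^J$ is computed in the whole space and works simultaneously for all domains and boundary conditions. In \eqref{eq:example} the equation stays unchanged, and the boundary condition becomes $\partial_{\mathbf n}u=\xi_J+c_0^J+c_1^Ju$.

The proof constructs an effective equation at each scale. This idea is due to Wilson and Polchinski \cite{Po}, and was brought to stochastic equations by Kupiainen \cite{Ku} and Duch \cite{Du}. Our discrete flow and the equation for its remainder are modelled on the last two papers. Finite range decompositions and the extraction of local terms by Taylor expansion are familiar from the renormalization group, see \cite{BS}.

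Three observations make the method work at a boundary. First, interior forces and boundary data are both functionals on the test functions that vanish on $\partial\dom$ to the same order as Green's matrix. Second, Green's matrix splits into smooth pieces of finite range, each of which equals its whole-space counterpart outside a boundary layer of the same scale. Independence then controls all fluctuations. Third, the expectation of a boundary layer has a Taylor expansion on $\partial\dom$ whose divergent terms are, by Green's formula, changes of the boundary conditions.

\subsection*{Outline}
\begin{itemize}
\item \emph{Section~\ref{sec:prelim}:} Scaled norms, boundary value systems and noise.
\item \emph{Section~\ref{sec:green}:} Green and Poisson operators and their decomposition.
\item \emph{Section~\ref{sec:forms}:} Change of scale and localization for random multilinear forms.
\item \emph{Section~\ref{sec:main}:} Statement and proof of the main result, with examples.
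\end{itemize}

\subsection*{Notation and convention}
We have $0\in\N$. For $z=(t,x)$ put $|z|=|t|^{1/2m}+|x|$, and let $B(z,\mu)$ be the corresponding ball. The parabolic dimension is $D=n+2m$. In the length $|\beta|$ of a multi-index and in the order of a differential operator, $\partial_t$ counts $2m$ times. We write
\[
M=\R\times\overline\dom,\qquad \Sigma=\R\times\partial\dom,\qquad d(z)=\operatorname{dist}(x,\partial\dom),\qquad\mu_j=2^{-j}.
\]
The inner normal is $\mathbf n$, and $\nabla^ru$ is the array of spatial derivatives of order $r$. A superscript $\circ$ marks objects on the whole space $\R^{1+n}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Scaled Norms}
For $N\in\N$ and $0<\mu\le1$ let
\[
\|\varphi\|_{N,\mu}=\max_{|\beta|\le N}\mu^{|\beta|}\sup|\partial^\beta\varphi|.
\]
For non-integer $\sigma>0$, the norm $\|\varphi\|_{\sigma,\mu}$ contains in addition $\mu^\sigma$ times the parabolic H\"older seminorm of order $\sigma$. On $\Sigma$ we use tangential derivatives. Functions on $M$ extend to $\R^{1+n}$ with bounds in these norms that are uniform in $\mu$.

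We use Taylor's formula in the following form. Let $\mu\le\nu$ and $\|\varphi\|_{N+k+2m,\nu}\le1$. Then on $B(z,c\mu)$ the difference between $\varphi$ and its Taylor polynomial at $z$ of parabolic degree $<k$ has $\|\cdot\|_{N,\mu}$-norm $O((\mu/\nu)^k)$.

\subsection{Differential Boundary Value Systems}
Let $\mathcal A=\sum_{|\beta|\le2m}a_\beta(x)\partial_x^\beta$ with $a_\beta\in C_b^\infty(\R^n;\R^{e\times e})$, and put $L=\partial_t+\mathcal A$. For $i=1,\dots,me$ let $\mathcal B_i$ be a scalar-valued boundary differential operator of order $m_i<2m$, with smooth real coefficients independent of $t$. Put
\[
m_0=2m,\qquad m^*=\max_{i\ge1}m_i,\qquad\kappa=2m-1-m^*.
\]
Denoting principal symbols by $\#$, we assume throughout:
\begin{itemize}
\item[(E)] The eigenvalues of $\mathcal A_\#(x,\mathrm i\theta)$ have real part $\ge c|\theta|^{2m}$ for all $x,\theta\in\R^n$.
\item[(LS)] Let $x\in\partial\dom$, let $\theta$ be tangential at $x$, and let $\operatorname{Re}\lambda\ge0$ with $(\lambda,\theta)\ne0$. Then $w\mapsto(\mathcal B_{i,\#}(x,\mathrm i\theta+\mathbf n\partial_y)w(0))_i$ is a bijection from the decaying solutions of $\lambda w+\mathcal A_\#(x,\mathrm i\theta+\mathbf n\partial_y)w=0$, $y>0$, onto $\mathbb C^{me}$.
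\end{itemize}
This includes the finite-dimensional systems of \cite{HL} with smooth autonomous coefficients. Taking $\theta=0$ in (LS) shows that the system is \emph{normal}: for each $k$, the coefficients of $\partial_{\mathbf n}^k$ in the $\mathcal B_i$ with $m_i=k$ are linearly independent.

We need the following classical results.

\begin{theorem}\label{thm:linear}
Let $\sigma>2m$ be non-integer and $T_0<\infty$.
\begin{enumerate}[(a)]
\item If $g_0\in C^{\sigma-2m}(M)$ and $g_i\in C^{\sigma-m_i}(\Sigma)$ vanish for $t\le t_0$, then $Lu=g_0$, $\mathcal B_iu=g_i$ has a unique solution in $C^\sigma$ that vanishes for $t\le t_0$. On $\{t\le t_0+T_0\}$ we have $\|u\|_{C^\sigma}\lesssim\sum_{i\ge0}\|g_i\|_{C^{\sigma-m_i}}$.
\item If $g_i=0$ for $i\ge1$, then $u(z)=\int_M\mathcal G(z,z')g_0(z')\,dz'$. Green's matrix $\mathcal G$ vanishes for $t<t'$ and is smooth on $M\times M$ off the diagonal. For $t-t'\le T_0$ and all $\beta,\beta'$,
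\[
|\partial_z^\beta\partial_{z'}^{\beta'}\mathcal G(z,z')|\lesssim|z-z'|^{-n-|\beta|-|\beta'|}.
\]
\end{enumerate}
The same statements hold on $\R^{1+n}$, with the fundamental solution $\mathcal G^\circ$.
\end{theorem}

Part (a) is Solonnikov's theorem \cite{So}; it allows time-dependent lower order coefficients. For (b) see \cite{EI,EZ}. Concerning the derivatives in $z'$, recall that by normality the adjoint problem is a backward problem of the same type \cite[Section~1.6]{Gr}, whose Green's matrix is the transpose of $\mathcal G$.

\subsection{Noise}
Fix one of the projections $\pi(t,x)=(t,x)$, $\pi(t,x)=t$, $\pi(t,x)=x$, and put accordingly
\[
(D_\pi,D_\pi')=(D,D-1),\quad(2m,2m),\quad(n,n-1).
\]
Let $\mathcal F(U)$ be an increasing family of $\sigma$-algebras indexed by the open subsets of the range of $\pi$. We assume that $\mathcal F(U_1),\dots,\mathcal F(U_k)$ are independent whenever the $U_s$ are pairwise disjoint.

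\begin{definition}\label{def:noise}
An \emph{interior noise of dimension} $a\in(0,D_\pi/2]$ is a series $\xi=\sum_{j\ge0}\zeta_j$ of random smooth functions on $\R^{1+n}$, vanishing for $t\le0$, such that for some $\epsilon>0$, all $p<\infty$ and all $\beta$:
\begin{itemize}
\item[(N1)] $\sup_z\|\partial^\beta\zeta_j(z)\|_{L_p(\Omega)}\lesssim_{p,\beta}\mu_j^{-a-|\beta|}$;
\item[(N2)] $\zeta_j(z)$ is $\mathcal F(\pi B(z,\mu_j))$-measurable;
\item[(N3)] if $l\ge j$ and $\psi$ is supported in a ball of radius $\mu_j$, then
\[
\Big\|\int\zeta_l\psi\Big\|_{L_p(\Omega)}\lesssim_p2^{-\epsilon(l-j)}\mu_j^{D-a}\|\psi\|_{2m,\mu_j},
\]
where the integral is over $M$ or over $\R^{1+n}$.
\end{itemize}
A \emph{boundary noise of dimension} $a\in(0,D'_\pi/2]$ is defined in the same way, but in (N3) the integral is over $\Sigma$ and $D$ is replaced by $D-1$.

A \emph{regularization} of $\xi$ is a sequence $\xi_J=\zeta_0+\dots+\zeta_{J-2}+\zeta_J'$, where $\zeta_J'$ satisfies the conditions on $\zeta_{J-1}$ uniformly in $J$.
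\end{definition}

\begin{example}
Let $W$ be white noise on $(0,\infty)\times\R^n$, and let $\varrho_j$ be a mollifier of scale $\mu_{j+1}$ supported in $\{t>0\}$. Put $\varrho_{-1}=0$ and $\zeta_j=(\varrho_j-\varrho_{j-1})*W$. This exhibits $W$ as an interior noise of dimension $D/2$. Indeed, the $L_2$-norm of the convolution of $1_M\psi$ with the reflected kernel $\varrho_l-\varrho_{l-1}$ is $O(2^{-(l-j)/2}\mu_j^{D/2})$, which gives (N3). Any other such mollifier gives a regularization.

Likewise, white noise on $(0,\infty)\times\partial\dom$ is a boundary noise of dimension $(D-1)/2$; here one normalizes the mollifiers to have integral one over $\Sigma$. White noise in time has dimension $m$, with $\pi(t,x)=t$. Multiplying $\zeta_j$ by a positive power of $\mu_j$ produces noises of every smaller dimension.
\end{example}

\section{Green and Poisson Operators}\label{sec:green}

\subsection{Boundary Data as Forces}
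A \emph{regular force} is a finite tuple $f=(f_0,(p_\beta))$ of $\R^e$-valued functions, with $f_0$ defined on $M$ and the $p_\beta$ on $\Sigma$. It acts on test functions by
\[
f(\psi)=\int_Mf_0\cdot\psi+\sum_\beta\int_\Sigma p_\beta\cdot\partial^\beta\psi .
\]
The indices $\beta$ will range over a fixed finite set. We put
\[
[f]_{\sigma,\mu}=\|f_0\|_{\sigma-2m,\mu}+\sum_\beta\mu^{-1-|\beta|}\|p_\beta\|_{\sigma-2m+1+|\beta|,\mu}.
\]
If $f$ vanishes for large negative times and $z\in M\setminus\Sigma$, let $Kf(z)=f(\mathcal G(z,\cdot))$, where $f$ is applied to each row.

\begin{lemma}\label{lem:layers}
\begin{enumerate}[(a)]
\item There are differential operators $\mathcal Q_i^\beta$ on $\Sigma$ of order at most $|\beta|+m_i+1-2m$, equal to zero if this number is negative, with the following property. If $[f]_{\sigma,1}<\infty$, then $u=Kf$ is the solution of
\[
Lu=f_0,\qquad\mathcal B_iu=\sum_\beta\mathcal Q_i^\beta p_\beta .
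\]
In particular, $\partial_{z'}^\beta\mathcal G(z,z')=0$ for $z'\in\Sigma$ and $|\beta|<\kappa$.
\item There are boundary differential operators $\mathcal C_i$ of order at most $2m-1-m_i$ such that the force $\psi\mapsto\sum_i\int_\Sigma g_i\,\mathcal C_i\psi$ produces the solution of $Lu=0$, $\mathcal B_iu=g_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By approximation we may take smooth data. Write $\tr_kv=\partial_{\mathbf n}^kv|_\Sigma$. Green's formula reads
\[
\int_Mv\cdot L^*\psi=\int_MLv\cdot\psi+\sum_{k<2m}\int_\Sigma\tr_kv\cdot\mathcal D_k\psi .
\]
Here $\mathcal D_k$ has order $2m-1-k$, and its coefficient of $\tr_{2m-1-k}$ is invertible by (E). Take for $\psi$ the rows of $\mathcal G(z,\cdot)$. This shows that the force $\sum_k\int_\Sigma\tr_kv\cdot\mathcal D_k\psi$ produces $v-K(Lv)$, which is the solution of
\begin{equation}\label{eq:layer}
Lu=0,\qquad\mathcal B_iu=\mathcal B_iv=\sum_{k\le m_i}b_{ik}\tr_kv .
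\end{equation}
The $b_{ik}$ are tangential operators of order at most $m_i-k$. The traces $\tr_kv$, $k<2m$, can be prescribed freely.

(a) Suppose that $L^*\psi=0$ near $\Sigma$. The equation expresses all traces of $\psi$ through $\tr_0\psi,\dots,\tr_{2m-1}\psi$, and these are expressed through the $\mathcal D_k\psi$ by a triangular system. Hence $\partial^\beta\psi|_\Sigma=\sum_kq_k^\beta\mathcal D_k\psi$, with differential operators $q^\beta_k$ on $\Sigma$ of order at most $|\beta|-(2m-1-k)$. Apply this to the rows of $\mathcal G(z,\cdot)$, integrate by parts on $\Sigma$, and use \eqref{eq:layer} with $\tr_kv=(q_k^\beta)^*p_\beta$. If $|\beta|<\kappa$, then all $\mathcal Q_i^\beta$ vanish. So $Kf=0$ for every choice of $p_\beta$, which gives the last claim.

(b) By normality we can solve $\mathcal B_iv=g_i$ successively for $\tr_0v,\tr_1v,\dots$, using a smooth right inverse of the leading coefficients at each order. Then $\tr_kv$ is a sum of tangential operators of order at most $k-m_i$ applied to the $g_i$. Insert this into the force above and integrate by parts on $\Sigma$.
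\end{proof}

Let $\mathcal T$ be the space of $\psi\in C_c^\infty(M;\R^e)$ whose derivatives of order $<\kappa$ vanish on $\Sigma$. A \emph{force} is a linear functional on $\mathcal T$. Fix $\mathfrak d\in C^\infty(\overline\dom)$ comparable to $d$. By Taylor's formula in the normal direction,
\begin{equation}\label{eq:hadamard}
\|\psi/\mathfrak d^\kappa\|_{N,\nu}\lesssim\nu^{-\kappa}\|\psi\|_{N+\kappa,\nu},\qquad\psi\in\mathcal T .
\end{equation}

\subsection{A Finite Range Decomposition}
Let $\chi\in C_c^\infty(B(0,1))$ be equal to one on $B(0,\frac12)$, and let $\chi_j(z)=\chi(\mu_j^{-2m}t,\mu_j^{-1}x)$. Choose $\theta_j\in C^\infty(\overline\dom)$ with $\theta_j=1$ for $d\le2\mu_j$, $\theta_j=0$ for $d\ge3\mu_j$ and $\|\theta_j\|_{N,\mu_j}\lesssim_N1$. Define the kernels
\[
K_j(z,z')=\chi_j(z-z')\big[\mathcal G^\circ+\theta_j(x')(\mathcal G-\mathcal G^\circ)\big](z,z'),\qquad S_j=\mathcal G-K_j,\qquad\Gamma_j=K_j-K_{j+1},
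\]
and $K_j^\circ=\chi_j\mathcal G^\circ$. They all vanish for $t<t'$. The kernels $K_j$ and $\Gamma_j$ are supported in $\{|z-z'|\le\mu_j\}$, and $K_j=K_j^\circ$ where $d(z')\ge3\mu_j$. We use the same letters for the associated operators.

\begin{lemma}\label{lem:decomp}
The kernels $S_j$ and $\Gamma_j$ are smooth on $M\times M$, and their $z'$-derivatives of order $<\kappa$ vanish for $z'\in\Sigma$. For $t-t'\le2$ and any derivative in $(z,z')$,
\[
|\partial^\beta S_j|+|\partial^\beta\Gamma_j|\lesssim\mu_j^{-|\beta|}(\mu_j+|z-z'|)^{-n}.
\]
Moreover, for non-integer $\sigma>2m$ and regular forces $f$,
\begin{equation}\label{eq:schauder}
\|K_jf\|_{\sigma,\mu_j}\lesssim\mu_j^{2m}[f]_{\sigma,\mu_j}.
\end{equation}
The same holds on $\R^{1+n}$.
\end{lemma}
\begin{proof}
Write $\mu=\mu_j$. We have $\Gamma_j=S_{j+1}-S_j$ and
\[
S_j=(1-\chi_j)\mathcal G+\chi_j(1-\theta_j)(\mathcal G-\mathcal G^\circ).
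\]
Theorem~\ref{thm:linear} and Lemma~\ref{lem:layers} take care of the first summand. On the support of the second one, $d(z')\ge2\mu$ and $|z-z'|\le\mu$. The function $w=\partial_{z'}^{\beta'}(\mathcal G-\mathcal G^\circ)(\cdot,z')$ solves $Lw=0$ and vanishes before time $t'$. Let $\phi$ be a spatial cut-off, equal to one within distance $\frac32\mu$ of $x'$ and supported within distance $2\mu$. Then $\phi w$ is the convolution of $[L,\phi]w$ with $\mathcal G^\circ$. The commutator is $O(\mu^{-2m-n-|\beta'|})$ and is supported at distance at least $\mu/2$ from $x$. Hence $|\partial^\beta w(z)|\lesssim\mu^{-n-|\beta|-|\beta'|}$, as required.

It suffices to prove \eqref{eq:schauder} on a ball $B(z,\mu)$. By the support of $K_j$ we may assume that $f$ is supported in $B(z,3\mu)$. Let $[f]_{\sigma,\mu}\le1$. Lemma~\ref{lem:layers} and Theorem~\ref{thm:linear}(a) give $\|Kf\|_{C^\sigma}\lesssim\mu^{2m-\sigma}$. Since $Kf$ vanishes before time $t-(3\mu)^{2m}$, integration in time yields $|\partial^\beta Kf|\lesssim\mu^{2m-|\beta|}$ on $B(z,\mu)$ for $|\beta|<\sigma$. The kernel bound gives the same estimates for $S_jf$, and $K_jf=Kf-S_jf$.
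\end{proof}

In particular, $\Gamma_jf$ is defined for every force $f$ that is continuous in some $C^N$-norm.

\section{Random Multilinear Forms}\label{sec:forms}

A \emph{form} is a possibly random map $Y(\psi;\Phi_1,\dots,\Phi_k)$ which is linear in $\psi\in\mathcal T$ and in each of its \emph{legs} $\Phi_s$. The legs are smooth functions on $M$ with values in finite-dimensional spaces. On $\R^{1+n}$ we take $\psi\in C_c^\infty$. Put
\[
|Y|_{z,j}=\mu_j^{-D}\sup\big\{|Y(\psi;\Phi_1,\dots,\Phi_k)|:\operatorname{supp}\psi\subset B(z,\mu_j),\ \|\psi\|_{N,\mu_j}\le1,\ \|\Phi_s\|_{N,\mu_j}\le1\big\}.
\]
For a force $f$, which is the case $k=0$, let $\|f\|_j=\sup_z|f|_{z,j}$. For $N$ large we have $\|f\|_j\lesssim[f]_{\sigma,\mu_j}$. By Lemma~\ref{lem:decomp}, for every $N'$,
\begin{equation}\label{eq:Gamma}
\|\Gamma_jf\|_{N',\mu_j}\lesssim\mu_j^{2m}\|f\|_j,
\end{equation}
and the analogous estimate holds on balls of radius comparable to $\mu_j$.

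We use the following terminology.
\begin{itemize}
\item $Y$ has \emph{size $B$ at scale $j$} if $\sup_z\big\||Y|_{z,j}\big\|_{L_p(\Omega)}\lesssim_pB$ for all $p<\infty$. \emph{Convergence at scale $j$} refers to the same seminorms.
\item $Y$ is \emph{$\mu$-local} if $Y(\psi;\cdot)$ depends only on the restrictions of the legs to the $c\mu$-neighbourhood $U$ of $\operatorname{supp}\psi$, and is $\mathcal F(\pi U)$-measurable.
\item A $\mu$-local form is a \emph{boundary layer} if it vanishes for $\psi$ supported in $\{d\ge c\mu\}$.
\end{itemize}
The numbers $N$ and $c$ may increase a finite number of times in the course of the proof. They never depend on $p$ or on the scales.

\subsection{Change of Scale}

\begin{lemma}\label{lem:scale}
Let $Y$ be $\mu_l$-local and of size $B$ at scale $l$. Let $j\le l$ and $q=\mu_l/\mu_j$. Then at scale $j$ the form $Y$ has size
\begin{enumerate}[(a)]
\item $B$ in general;
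\item $q^{D_\pi/2}B$ if $\E Y=0$;
\item $q^{1+\kappa+D'_\pi/2}B$ if $\E Y=0$ and $Y$ is a boundary layer.
\end{enumerate}
For forces we also have $\|f\|_j\lesssim\|f\|_l$, with the same $N$ on both sides.
\end{lemma}
\begin{proof}
Let $\mu=\mu_l$ and $\nu=\mu_j$, and take arguments of norm at most one at scale $\nu$. A partition of unity splits $\psi$ into $O(q^{-D})$ pieces, each supported in a ball of radius $\mu$ and of bounded norm at scale $\mu$. The triangle inequality gives (a) and the last claim.

For (b) and (c), first let the arguments be deterministic. Divide the range of $\pi$ into cells of parabolic diameter $\mu$ and sort the pieces by cells. There are $O(q^{-D_\pi})$ cells with $O(q^{D_\pi-D})$ pieces each. By locality, the contributions of the cells fall into boundedly many families of independent centered variables. The Marcinkiewicz-Zygmund inequality gives
\[
\|Y(\psi;\Phi_1,\dots,\Phi_k)\|_{L_p}\lesssim q^{-D_\pi/2}q^{D_\pi-D}\mu^DB=\nu^Dq^{D_\pi/2}B .
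\]
In case (c), only $O(q^{-D_\pi'})$ cells with $O(q^{D'_\pi-D+1})$ pieces each contribute. By \eqref{eq:hadamard}, these pieces have norm $O(q^\kappa)$. This gives the bound $\nu^Dq^{1+\kappa+D'_\pi/2}B$.

It remains to move the supremum over the arguments inside the $L_p$-norm. Extend the legs, cut them off outside $B(z,c\nu)$, and expand them in Fourier series on a parabolic box of size comparable to $\nu$. Do the same with $\psi$ if $d(z)\ge3\nu$, and with $\psi\,(\nu/\mathfrak d)^\kappa$ otherwise. Thus each argument is a series in a fixed deterministic system. For $\psi$ this system lies in $\mathcal T$, after multiplication by a cut-off and, in the second case, by $(\mathfrak d/\nu)^\kappa$. The norms of its elements grow like a fixed power of the frequency. If $N$ is increased, the coefficients decay like any prescribed power, uniformly over the arguments. Summing the bounds for deterministic arguments completes the proof.
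\end{proof}

\subsection{Localization}
For $\beta=(\beta_1,\dots,\beta_k)$ we write $|\beta|=\sum_s|\beta_s|$ and $\partial^\beta\Phi=(\partial^{\beta_1}\Phi_1,\dots,\partial^{\beta_k}\Phi_k)$.

\begin{lemma}\label{lem:loc}
Let $\rho\in\R\setminus\mathbb Z$, $\epsilon=\operatorname{dist}(\rho,\mathbb Z)$ and $\mu=\mu_l$. Let $Y$ and $Y^\circ$ be deterministic $\mu$-local forms on $M$ and $\R^{1+n}$, of size $\mu^\rho$ at scale $l$. Assume that they agree for $\psi$ supported in $\{z\in M:d\ge c\mu\}$. Then there is a form
\begin{equation}\label{eq:Lambda}
\Lambda_lY=\sum_{\rho+|\beta|<0}\int_Mc_\beta(\psi,\partial^\beta\Phi)+\sum_{\rho+1+|\beta_0|+|\beta|<0}\int_\Sigma c_{\beta_0,\beta}(\partial^{\beta_0}\psi,\partial^\beta\Phi),
\end{equation}
which depends linearly and continuously on $(Y,Y^\circ)$ and has the following properties.
\begin{enumerate}[(a)]
\item The tensor-valued coefficients are smooth. For all $N'$,
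\[
\|c_\beta\|_{N',\mu}\lesssim\mu^{\rho+|\beta|},\qquad\|c_{\beta_0,\beta}\|_{N',\mu}\lesssim\mu^{\rho+1+|\beta_0|+|\beta|}.
\]
In particular, $\Lambda_lY$ has size $2^{-\epsilon(j-l)}\mu_j^\rho$ at every scale $j\ge l$.
\item $Y-\Lambda_lY$ has size $2^{-\epsilon(l-j)}\mu_j^\rho$ at every scale $j\le l$.
\item The $c_\beta$ are defined on $\R^{1+n}$ and depend only on $Y^\circ$, in a translation covariant way. Statements (a) and (b) also hold for $Y^\circ$ and $\Lambda_l^\circ Y^\circ=\sum_\beta\int_{\R^{1+n}}c_\beta(\psi,\partial^\beta\Phi)$.
\item The second sum in \eqref{eq:Lambda} vanishes if $\rho+1+\kappa>0$. If $Y$ and $Y^\circ$ vanish for $\psi$ supported in $\{t\le0\}$, then all coefficients vanish for $t\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j\le l$, $\nu=\mu_j$ and $q=\mu/\nu$.

\emph{Step 1: the interior.} Take $\varrho\in C_c^\infty(B(0,1)\cap\{t<0\})$ with integral one. Let $\varrho_z$ be its $L_1$-normalized copy of scale $\mu$ at $z$, and put $Y_z^\circ(\psi;\Phi)=Y^\circ(\varrho_z\psi;\Phi)$. Then $Y^\circ=\int Y_z^\circ\,dz$.

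Let $k_0\in\N$ be minimal with $\rho+k_0>0$. Insert the Taylor expansions at $z$ of $\psi$ and of the legs into $Y_z^\circ$, and let $P_z$ be the sum of the terms of total degree $<k_0$. The coefficient of a term of total degree $k'$ is a value of $Y_z^\circ$ on monomials centered at $z$. It is therefore smooth in $z$, with $\|\cdot\|_{N',\mu}$-norms $O(\mu^{\rho+k'})$. Integration by parts moves all derivatives off $\psi$ and gives
\[
\int P_z\,dz=\sum_{|\beta|<k_0}\int_{\R^{1+n}}c_\beta(\psi,\partial^\beta\Phi)=:I^\circ,
\]
with $c_\beta$ as in (a). Let $I$ be the same expression with the integrals restricted to $M$.

For arguments of norm at most one at scale $\nu$, Taylor's formula gives
\[
|Y_z^\circ-P_z|\lesssim\mu^\rho q^{k_0}\le\nu^\rho q^\epsilon .
\]
If $\psi$ is supported in a ball of radius $\nu$, only a set of points $z$ of measure $O(\nu^D)$ contributes. This proves (b) for $Y^\circ-I^\circ$.

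Now let $c'$ be large, and let $\vartheta$ be the indicator function of $\{z\in M:d(z)\ge c'\mu\}$. The form $\int\vartheta(z)(Y_z^\circ-P_z)\,dz$ is defined on $M$ and satisfies the bound in (b). The form
\[
Y'=Y-I-\int\vartheta(z)(Y_z^\circ-P_z)\,dz
\]
is $\mu$-local and has size $\mu^\rho$ at scale $l$. For $\psi$ supported in $\{d\ge2c'\mu\}$ it equals $Y-I-(Y^\circ-I^\circ)=0$. So it is a boundary layer.

\emph{Step 2: the boundary.} For $y\in\Sigma$ choose bump functions $\tilde\varrho_y$ on $M$ with the following properties:
\begin{itemize}
\item $\tilde\varrho_y$ is supported in the part of $B(y,c''\mu)$ that precedes $y$ in time;
\item $\int_\Sigma\tilde\varrho_y(z)\,dy=1$ whenever $d(z)\le3c'\mu$;
\item $|\partial_{y,z}^{\beta}\tilde\varrho_y(z)|\lesssim\mu^{1-D-|\beta|}$ for all $\beta$.
\end{itemize}
They are obtained by dividing a nonnegative bump at $y$, of scale a large multiple of $\mu$, by its integral over $y$, and cutting off in $d(z)$. Write $\psi=\mathfrak d^\kappa\tilde\psi$. Then $Y'=\int_\Sigma Y_y'\,dy$, where $Y_y'=Y'(\tilde\varrho_y\mathfrak d^\kappa\tilde\psi;\Phi)$. As a form in $(\tilde\psi,\Phi)$, with the norms at scale $\mu$, $Y'_y$ is $O(\mu^{\rho+1+\kappa})$.

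Let $k_1\in\N$ be minimal with $\rho+1+\kappa+k_1>0$. Expand $\tilde\psi$ and the legs at $y$, and let $P_y'$ be the sum of the terms of total degree $<k_1$. The coefficient of a term of degree $k'$ is smooth in $y$, with $\|\cdot\|_{N',\mu}$-norms $O(\mu^{\rho+1+\kappa+k'})$. On $\Sigma$, a derivative $\partial^{\beta'}\tilde\psi$ is a fixed smooth combination of derivatives of $\psi$ of order at most $|\beta'|+\kappa$. Hence $\int_\Sigma P_y'\,dy$ is a sum of the second kind in \eqref{eq:Lambda}, with the bounds in (a). We put $\Lambda_lY=I+\int_\Sigma P'_y\,dy$.

For arguments of norm at most one at scale $\nu$, Taylor's formula and \eqref{eq:hadamard} give
\[
|Y_y'-P_y'|\lesssim\mu^{\rho+1+\kappa}\nu^{-\kappa}q^{k_1}\le\nu^{\rho+1}q^\epsilon .
\]
Only a subset of $\Sigma$ of measure $O(\nu^{D-1})$ contributes. This proves (b).

At a scale $j\ge l$, the terms of \eqref{eq:Lambda} have size $\mu_j^\rho(\mu/\mu_j)^s$, where $s=\rho+|\beta|$ or $s=\rho+1+|\beta_0|+|\beta|$. In both cases $s\le-\epsilon$, which completes (a). Statements (c) and (d) are clear from the construction, since all bumps lie in the past of their base points.
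\end{proof}

\section{Nonlinear Parabolic Problems}\label{sec:main}

\subsection{Some Notation and Assumptions}
Let $\xi=(\xi^\ell)$ be a finite family of interior and boundary noises of dimensions $a_\ell$, with common $\pi$ and $\mathcal F$. Fix $r\in\N$ and $\alpha\in\R$ with $a_0:=\alpha+r>0$. The solution will have regularity $-\alpha$.

A \emph{monomial} is an expression
\[
v=c(t,x)\,\partial_x^{\beta_1}u_{p_1}\cdots\partial_x^{\beta_k}u_{p_k}\,(\xi^\ell)^\iota,\qquad|\beta_s|\ge r,\quad\iota\in\{0,1\},
\]
with a deterministic coefficient $c\in C_b^\infty$. Its \emph{dimension} is
\[
\dim v=h_v+\iota a_\ell,\qquad\text{where }h_v=\sum_s(\alpha+|\beta_s|).
\]
We assume that each $F_i$, $i\ge0$, is a finite sum of monomials with $k+\iota\ge1$. Interior noises occur only in $F_0$, whose coefficients are given on $\R^{1+n}$. Boundary noises occur only in the $F_i$ with $i\ge1$. Let $\mathcal V$ be the set of all these monomials. The \emph{gain} of a monomial $v$ of $F_i$ is
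\[
\delta_v=\alpha+m_i-\dim v .
\]
We assume that some monomial contains $u$, and let $\delta_*$ be the least gain among those that do. Our assumptions are:
\begin{itemize}
\item[(S1)] $\delta_v>0$ for all $v\in\mathcal V$.
\item[(S2)] Let $v,w\in\mathcal V$, possibly equal, be such that $v$ contains a noise and at least one of them contains $u$. Then $\delta_w>h_v$ if $v$ belongs to $F_0$, and $\delta_w>h_v+m^*-m_i$ if $v$ belongs to $F_i$ with $i\ge1$.
\end{itemize}
Condition (S1) is subcriticality. Condition (S2) rules out divergent variances, against which deterministic counterterms are of no use. It follows from (S1) when the noise is additive and enters only the interior equation and the boundary conditions of highest order.

We call $(u_0,(g_i))$ \emph{smooth data} if \eqref{eq:problem} with $\xi=0$ has a solution $h\in C^\infty([0,T_h]\times\overline\dom)$ for some $T_h>0$. This is the case for $C^\infty$ data satisfying the compatibility conditions of all orders.

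For $s\le0$ and a distribution $w$ on $(0,T)\times\dom$, let
\[
\|w\|_{\mathscr C^s_T}=\sup\mu_j^{-s-D}|w(\varphi)| .
\]
The supremum is over $j\ge0$, points $z$ with $d(z)\ge6\mu_j$, and test functions $\varphi$ supported in $B(z,\mu_j)\cap\{0<t<T\}$ with $\|\varphi\|_{N_0,\mu_j}\le1$. Here $N_0$ is a sufficiently large fixed integer. This norm measures both the interior regularity and the growth at the boundary; for instance, it is finite if $|w|\le d^{\,s}$.

\subsection{Statement of the Main Result}

\begin{theorem}\label{thm:main}
Assume \textup{(E)}, \textup{(LS)}, \textup{(S1)} and \textup{(S2)}. Let $\xi_J$ be a regularization of $\xi$, and let $\gamma_0\in(0,\delta_*)\setminus\{a_0\}$. There are counterterms $C_i^J(u)$, $i=0,\dots,me$, with the following properties.
\begin{enumerate}[(i)]
\item $C_i^J$ is a finite sum of monomials without noise, of dimension at most $\alpha+m_i-\delta_*$. All counterterms vanish if the noise vanishes.
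\item For given $r$, $\alpha$ and $a_\ell$, the term $C_0^J$ depends only on $\mathcal A$, $F_0$ and the law of the interior noises. It depends neither on $\dom$ nor on the boundary conditions, and it vanishes if there is no interior noise. Its coefficients are independent of $x$ if $\mathcal A$, $F_0$ and this law are invariant under spatial translations.
\item For all smooth data there are a random time $T>0$, with $\E\,T^{-p}<\infty$ for all $p$, and a random distribution $u$ on $(0,T)\times\dom$ such that the following holds. With probability tending to one, the problem
\begin{equation}\label{eq:renormalized}
\begin{aligned}
\partial_tu_J+\mathcal Au_J&=F_0(u_J,\xi_J)+C_0^J(u_J)+g_0,\\
\mathcal B_iu_J&=F_i(u_J,\xi_J)+C_i^J(u_J)+g_i,\qquad i=1,\dots,me,\\
u_J(0)&=u_0
\end{aligned}
\end{equation}
has a unique smooth solution on $[0,T]\times\overline\dom$. As $J\to\infty$, we have in probability
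\[
u_J\to u\ \text{ in }\mathcal D'\big((0,T)\times\dom\big),\qquad\|\nabla^r(u_J-u)\|_{\mathscr C_T^{-a_0}}\to0 .
\]
Neither $T$ nor $u$ depends on the regularization.
\item Let $Z$ solve the linear problem with zero data in which only the monomials not containing $u$ are kept. Then almost surely $\nabla^r(u-Z)\in\mathscr C_T^{\min(\gamma_0-a_0,0)}$.
\end{enumerate}
\end{theorem}

By (i), the term $C_i^J$ contains only derivatives of $u$ of order less than $m_i$. So \eqref{eq:renormalized} is a classical semilinear problem with the original principal part. By (iv), the counterterms do not suppress an additive noise: $u$ has the same leading singularity as $Z$.

\begin{example}\label{ex:main}
In (a)--(c), we take $\alpha$ slightly larger than the value indicated.
\begin{enumerate}[(a)]
\item \emph{The $\Phi^4$ equation.} Let $\partial_tu-\Delta u=-u^3+\xi$ with $2\le a<3$ and $\alpha=a-2$. This is the whole subcritical range. It includes white noise for $n=2,3$, and noise arbitrarily close to white for $n=4$. Here $\delta_*=2-2\alpha$. On every smooth domain and for every oblique derivative condition, a boundary counterterm $c_0^J+c_1^Ju$ suffices. The Dirichlet condition needs none if $\alpha<2/3$.
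\item \emph{Boundary white noise.} In \eqref{eq:example} we have $a=3/2$ and $\alpha=1/2$, and the counterterms are those announced in the introduction. The theorem also allows any polynomial of degree four in the interior and of degree two in the boundary condition.
\item \emph{Coupled KPZ equations} on an interval, with any boundary conditions satisfying (LS). Take $r=1$ and $\alpha=-1/2$.
\item \emph{Multiplicative boundary noise.} Take any system, and let the conditions of highest order read $\mathcal B_iu=H_i(u)\xi$, with polynomials $H_i$ and $a<m^*$. Add any polynomial terms in which the total number of derivatives is less than the order of the respective equation. Then (S1) and (S2) hold with $r=0$ and small $\alpha>0$. This covers the Cahn-Hilliard equation with a flux $H(u)\xi$, where $\xi$ is white in time, or white in space and time if $n\le2$.
\end{enumerate}
\end{example}

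\begin{remark}
The theorem is local in time, and is restricted to polynomial nonlinearities and smooth data. The coefficients of the counterterms are functions. They depend on $t$ because the noise starts at time zero, and on $x$ through the operator and the geometry. As always in renormalization, they are fixed only up to finite terms; our choice is determined by the decompositions of $\xi$ and $\mathcal G$.
\end{remark}

\subsection{The Effective Force}
Multiplying the noises by a cut-off in time, we may assume that they vanish for $t\ge2$. We fix $J$ and write $\zeta_{J-1}$ for $\zeta'_J$. Put $\sigma=2m+\frac12$ and $\omega=\alpha+2m$, so that $\omega-1-\kappa=\alpha+m^*$.

Let $\Phi=(\Phi^0,(\Phi^\ell))$ be a smooth field, where $\Phi^0$ stands for $\nabla^ru$ and $\Phi^\ell$ for $\xi^\ell$. Each $v\in\mathcal V$ defines a regular force $V^v[\Phi]$. It is $\int_Mv\cdot\psi$ if $v$ belongs to $F_0$, and $\int_\Sigma v\,\mathcal C_i\psi$ if $v$ belongs to $F_i$ with $i\ge1$. We regard $\tau\in\N^{\mathcal V}$ as a multiset of monomials and put $\delta(\tau)=\sum_v\tau_v\delta_v$. Choose
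\[
\gamma=\tfrac12\min\{1,a_0,\min_v\delta_v\},\qquad n_*\in\N\ \text{ with }\ n_*\gamma\ge\omega+1 .
\]
The \emph{bare force} is
\[
V[\Phi]=\sum_{1\le|\tau|\le n_*}\lambda^\tau V^\tau[\Phi],
\]
with formal parameters $\lambda=(\lambda_v)$. For $|\tau|\ge2$, the $V^\tau$ are the counterterms. They will be deterministic, local, independent of the $\Phi^\ell$, and zero for $t\le0$.

For $0\le j\le J$ we define the \emph{effective force} $V_j=\sum_\tau\lambda^\tau V_j^\tau$ as the formal power series which solves
\begin{equation}\label{eq:effective}
V_j[\Phi]=V\Big[\Phi+\Big(\nabla^rK_jV_j[\Phi],\ \sum_{j\le l<J}\zeta_l\Big)\Big].
\end{equation}
This is a recursion in $|\tau|$. Each $V_j^\tau[\Phi]$ is a regular force and a polynomial in $\Phi$.

We set $V_{J+1}=V$, $\hat\Gamma_j=\Gamma_j$ for $j<J$, and $\hat\Gamma_J=K_J$, and from now on we interpret $\zeta_J$ as zero. Then
\begin{equation}\label{eq:flow}
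V_j[\Phi]=V_{j+1}\big[\Phi+(\nabla^r\hat\Gamma_jV_j[\Phi],\zeta_j)\big],\qquad0\le j\le J .
\end{equation}
For $j=J$ this is \eqref{eq:effective}. For $j<J$, the left-hand side solves the equation which defines $V_{j+1}$ at the shifted field, and this equation has only one formal solution.

We need two variants. We write $\bar V$ and $\bar V_j$ for the objects obtained by deleting all counterterms and all $\zeta_l$. We write $V^\circ$ and $V_j^\circ$ for the objects on $\R^{1+n}$ built from $K^\circ_j$, the monomials of $F_0$ and the interior counterterms.

The following facts are immediate from \eqref{eq:effective}, by induction on $|\tau|$.
\begin{itemize}
\item $V_j^\tau$ is $\mu_j$-local. Its restriction to $\{t\le0\}$ depends only on the restriction of $\Phi$ to that set, and equals the restriction of $\bar V_j^\tau$.
\item $V_j^\tau$ and $V_j^{\circ,\tau}$ agree for $\psi$ supported in $\{z\in M:d\ge c\mu_j\}$.
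\end{itemize}

Split $V_j^\tau$ into symmetric multilinear forms $V_j^{\tau,\mathbf k}$, where $\mathbf k=(k_0,(k_\ell))$ counts the legs of each type. The counterterms will be read off from these forms. Hence, again by induction, $k_0$ is at most the number of factors $u$ in $\tau$, and $k_\ell$ is at most the number of factors $\xi^\ell$ in $\tau$.

For small $\eta>0$ put
\[
\rho^0(\tau,\mathbf k)=\delta(\tau)-\omega+k_0a_0+\sum_{\ell\ge1}k_\ell a_\ell,\qquad\rho=\rho^0-\eta|\tau| .
\]
We choose $\eta$ so small that $3\eta\le\gamma$, that $\delta_*-3\eta\ge\gamma_0$, and that $[\rho,\rho^0)$ contains no integer for the finitely many pairs $(\tau,\mathbf k)$ under consideration. Then $\rho\notin\mathbb Z$. Moreover, for integers $k$ the condition $\rho+k<0$ means $\rho^0+k\le0$, so it does not depend on $\eta$.

Call $\tau$ \emph{interior} if it contains only monomials of $F_0$. If $\tau$ is not interior, then $V_j^{\circ,\tau}=0$. Call $\tau$ \emph{active} if $|\tau|\ge2$, some monomial of $\tau$ contains a noise, and some monomial of $\tau$ contains $u$.

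Let $\tau$ be active and let $v\in\tau$ contain $\xi^\ell$. Then there is a second element $w\in\tau$ to which (S2) applies. It gives $\delta(\tau)-\omega>-a_\ell$ if $v$ belongs to $F_0$, and $\delta(\tau)-\omega+1+\kappa>-a_\ell$ otherwise. Recall the upper bounds for $a_\ell$ in Definition~\ref{def:noise} and that $D_\pi'\ge D_\pi-1$. After decreasing $\eta$ we obtain, for active $\tau$,
\begin{align}
&\rho+1+\kappa+D_\pi'/2>0,&&\text{and }\rho+D_\pi/2>0\text{ if $\tau$ is interior};\label{eq:var}\\
&\rho+1+\kappa>0,&&\text{and }\rho>0\text{ if $\tau$ is interior, when $\mathbf k$ has a noise leg}.\label{eq:leg}
\end{align}

Finally, a deterministic form with values in the regular forces is \emph{regular of size $B$ at scale $j$} if its $[\,\cdot\,]_{\sigma,\mu_j}$-norm is $O(B)$ whenever the legs $\Phi^0$ are bounded in $\|\cdot\|_{\sigma-r,\mu_j}$ and the noise legs are bounded in $\|\cdot\|_{\sigma,\mu_j}$.

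\begin{proposition}\label{prop:effective}
The counterterms can be chosen such that the following holds for $|\tau|\le n_*$, uniformly in $J$, both on $M$ and on $\R^{1+n}$.
\begin{enumerate}[(a)]
\item $V^{\tau,\mathbf k}$ and $V_J^{\tau,\mathbf k}$ are regular of size $\mu_J^\rho$ at scale $J$. Moreover, $\bar V_j^{\tau,\mathbf k}$ is regular of size $\mu_j^\rho$ at scale $j$.
\item $V_j^{\tau,\mathbf k}$ has size $\mu_j^\rho$ at scale $j$, for all $j\le J$.
\item For fixed $j$, the form $V_j^{\tau,\mathbf k}$ converges at scale $j$ as $J\to\infty$. The limit does not depend on the regularization.
\end{enumerate}
These counterterms have the properties (i) and (ii) of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
The exponents are designed for the following \emph{substitution rule}. Take a form of size $\mu_j^{\rho(\tau,\mathbf k)}$ at scale $j$.
\begin{itemize}
\item Filling a noise leg with $\zeta_j^\ell$ costs a factor $\mu_j^{-a_\ell}$. This follows from (N1) and the Sobolev embedding.
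\item Filling a leg $\Phi^0$ with $\nabla^r\Gamma_jY'$, where $Y'$ has size $\mu_j^{\rho(\tau',\mathbf k')}$, costs a factor $\mu_j^{\omega-a_0+\rho(\tau',\mathbf k')}$. This follows from \eqref{eq:Gamma}.
\end{itemize}
By locality and H\"older's inequality, the result has in both cases the size $\mu_j^\rho$ that belongs to its own indices. By \eqref{eq:schauder}, the second rule also holds for regular forms with $K_j$ in place of $\Gamma_j$.

\emph{Step 1: indices that are not active.} By (S1), the monomials of $F_i$ contain fewer than $m_i$ derivatives on each factor. Counting derivatives, and using that $\mathcal C_i$ has order at most $2m-1-m_i$, we see that $V^v$ is regular of size $\mu_j^\rho$ at every scale $j$. The claim on $\bar V_j$ now follows from \eqref{eq:effective} and the substitution rule.

If $|\tau|=1$, then $V_j^\tau-\bar V_j^\tau$ is either zero or the monomial with $\sum_{j\le l<J}\zeta_l$ in place of its noise. Apply (N3) to the product of the remaining factors, and move the supremum inside as in the proof of Lemma~\ref{lem:scale}. This gives (b) and (c). Statement (a) holds because $V_J^\tau=\bar V_J^\tau$.

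If $|\tau|\ge2$ and $\tau$ is not active, we put $V^\tau=0$. Then $V_j^\tau=\bar V_j^\tau$, and there is nothing more to prove.

\emph{Step 2: the increments.} For active $\tau$ we use induction, increasing in $|\tau|$ and, for fixed $\tau$, decreasing in the number of noise legs. We suppress $(\tau,\mathbf k)$ and put
\[
Y_l=(V_l-V_{l+1})-(\bar V_l-\bar V_{l+1}),\qquad0\le l\le J,
\]
where $\bar V_{J+1}=\bar V$. By \eqref{eq:flow}, $V_l-V_{l+1}$ is a finite sum of substitutions. They involve only forms with smaller $|\tau|$, or with the same $\tau$ and more noise legs. Thus $Y_l$ does not depend on the counterterm $V^\tau$, which has no noise legs.

By the induction hypothesis and the substitution rule, $Y_l$ has size $\mu_l^\rho$ at scale $l$, and it converges as $J\to\infty$ for fixed $l$. The form $Y_J$ is deterministic and regular of size $\mu_J^\rho$. All $Y_l$ vanish for $t\le0$. The same holds for $Y_l^\circ$, and Lemma~\ref{lem:loc} applies to the pair $(\E Y_l,\E Y_l^\circ)$. We define
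\begin{equation}\label{eq:counter}
V^{\tau,\mathbf k}=-\sum_{l=0}^J\Lambda_l\E Y_l,\qquad V^{\circ,\tau,\mathbf k}=-\sum_{l=0}^J\Lambda^\circ_l\E Y^\circ_l .
\end{equation}
If $\mathbf k$ has a noise leg, these sums vanish by \eqref{eq:leg} and Lemma~\ref{lem:loc}(d). So the counterterms are of the kind that we assumed.

\emph{Step 3: the estimates.} Telescoping gives
\begin{equation}\label{eq:three}
V_j-\bar V_j=-\sum_{l<j}\Lambda_l\E Y_l+\sum_{l=j}^J(\E Y_l-\Lambda_l\E Y_l)+\sum_{l=j}^J(Y_l-\E Y_l).
\end{equation}
By Lemma~\ref{lem:loc}, the terms of the first two sums have size $2^{-\epsilon|l-j|}\mu_j^\rho$ at scale $j$.

For the third sum, split the test function by a cut-off at distance $c\mu_l$ from $\Sigma$. This writes $Y_l-\E Y_l$ as a centered boundary layer plus a centered form that vanishes unless $\tau$ is interior. By Lemma~\ref{lem:scale}, their sizes at scale $j$ are
\[
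\mu_j^\rho\,2^{-(l-j)(\rho+1+\kappa+D_\pi'/2)}\qquad\text{and}\qquad\mu_j^\rho\,2^{-(l-j)(\rho+D_\pi/2)} .
\]
The exponents in brackets are positive by \eqref{eq:var}. Summing over $l$ gives (b).

Each term of \eqref{eq:three} converges for fixed $l$, to a limit that does not involve $\zeta_J'$. So (c) follows by dominated convergence. The argument on $\R^{1+n}$ is the same, without boundary layers.

For (a), suppose first that $k_0\ge1$. Then $\rho>r-2m$. So in \eqref{eq:Lambda} we have $r+|\beta|<2m$ in the first sum and $r+|\beta|<2m-1-|\beta_0|$ in the second. The densities therefore have the H\"older regularity required in $[\,\cdot\,]_{\sigma,\mu_J}$. If $k_0=0$, they are smooth. Lemma~\ref{lem:loc}(a) now shows that $\Lambda_l\E Y_l$ is regular of size $2^{-\epsilon(J-l)}\mu_J^\rho$ at scale $J$. This proves (a) for $V^\tau$, and hence for $V_J^\tau=\bar V_J^\tau+V^\tau+Y_J$.

\emph{Step 4: the form of the counterterms.} Put $\lambda=1$ and $\Phi^0=\nabla^ru$. Let $C_0^J$ be the sum of the interior densities in \eqref{eq:counter}. Let $C_i^J=\sum_{\beta_0}\mathcal Q_i^{\beta_0}p_{\beta_0}$, where the $p_{\beta_0}$ are the total surface densities.

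An interior monomial has dimension $k_0a_0+|\beta|\le\omega-\delta(\tau)$. A surface density has dimension at most $\omega-\delta(\tau)-1-|\beta_0|$. The operator $\mathcal Q_i^{\beta_0}$ raises this by at most $|\beta_0|+m_i+1-2m$, so the result is at most $\alpha+m_i-\delta(\tau)$. Since $\delta(\tau)\ge\delta_*$, we get the bound in (i). In particular, no time derivatives of $u$ occur.

If the noise vanishes, then $Y_l=0$ by induction. Property (ii) follows from Lemma~\ref{lem:loc}(c), because $Y_l^\circ$ is built from whole-space objects only. Indices with $|\tau|>n_*$ would have $\rho>0$, so the choice of $n_*$ plays no role.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:main}}
It remains to prove (iii) and (iv). From now on $\lambda=1$, and $V_j$ denotes the finite sum $\sum_{|\tau|\le n_*}V_j^\tau$. We fix $N$ large enough for all the estimates above. Extend $h$ to a function in $C_b^\infty(M)$, and put $f^h=\bar V[(\nabla^rh,0)]$. By Lemma~\ref{lem:layers}, it suffices to solve
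\begin{equation}\label{eq:mild}
f=V[(\nabla^ru_J,\xi_J)],\qquad u_J=h+K(f-f^h),\qquad f=f^h\ \text{ for }t\le0 .
\end{equation}

\emph{Step 1: pathwise bounds.} Let $A_J$ be the least number $\ge1$ such that
\[
\sup_z|V_j^{\tau,\mathbf k}|_{z,j}\le A_J\mu_j^{\rho-\eta},\qquad\|\zeta_j^\ell\|_{N,\mu_j}\le A_J\mu_j^{-a_\ell-\eta}
\]
for all $j\le J$ and all indices. Define $A_\infty$ in the same way from the limits in Proposition~\ref{prop:effective}.

The forms are deterministic outside a fixed time interval, and the corresponding part of $M$ is covered by $O(\mu_j^{-D})$ balls of radius $\mu_j$. A union bound with $p>D/\eta$ shows that the $A_J$ are bounded in every $L_p$ and that $A_J\to A_\infty$ in probability. For each $j$, the forms converge in probability uniformly in $z$.

Put $A=A_\infty+1$. We work on the event $\{A_J\le A\}$, whose probability tends to one. Below, $A'$ stands for quantities $CA^C$ with deterministic $C$, independent of $J$ and of the scales.

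Call $\Phi$ \emph{admissible at scale $j$} if
\[
\|\Phi^0\|_{N,\mu_j}\le c_0\mu_j^{-a_0},\qquad\|\Phi^\ell\|_{N,\mu_j}\le c_0A\mu_j^{-a_\ell-\eta},
\]
where $c_0$ is a large constant depending on $h$. Since $V_j^\tau$ has at most $|\tau|$ noise legs, admissible fields satisfy
\begin{equation}\label{eq:P1}
\|V_j^\tau[\Phi]\|_j\le A'\mu_j^{\delta(\tau)-3\eta|\tau|-\omega}\le A'\mu_j^{\gamma|\tau|-\omega}.
\end{equation}
For a force $R$ put
\[
E_j(\Phi,R)=V_{j+1}\big[\Phi+\big(\nabla^r\hat\Gamma_j(V_j[\Phi]+R),\zeta_j\big)\big]-V_j[\Phi].
\]
Expand this polynomial. By \eqref{eq:flow}, the terms of order $|\tau|\le n_*$ that do not contain $R$ cancel. The other terms without $R$ are $O(A'\mu_j^{(n_*+1)\gamma-\omega})$. If $\|R\|_j\le\mu_j$, then every term containing $R$ is $O(A'\mu_j^\gamma\|R\|_j)$. Therefore
\begin{equation}\label{eq:P2}
\|E_j(\Phi,R)\|_j\le A'\mu_j^{1+\gamma}\qquad\text{if $\Phi$ is admissible and }\|R\|_j\le\mu_j .
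\end{equation}
By multilinearity, the right-hand sides of \eqref{eq:P1} and \eqref{eq:P2} are also Lipschitz constants with respect to $\mu_j^{a_0}\|\Phi^0\|_{N,\mu_j}$ and $\mu_j^{-1}\|R\|_j$. For $j=J$ we take $R$ regular, and replace $\|\cdot\|_J$ by $[\,\cdot\,]_{\sigma,\mu_J}$ throughout. The estimates then follow from Proposition~\ref{prop:effective}(a) and \eqref{eq:schauder}.

\emph{Step 2: a fixed point problem.} Let $j_0<J$ be chosen later. Let $\tilde S$ be the kernel $S_{j_0}$ multiplied by a cut-off in $t-t'$, which equals one up to $\mu_{j_0}^{2m}$ and zero beyond $2\mu_{j_0}^{2m}$. As $\dom$ is bounded, Lemma~\ref{lem:decomp} gives
\[
\|\tilde Sf\|_{N+r,\mu_{j_0}}\lesssim(1+j_0)\mu_{j_0}^{2m}\|f\|_{j_0}.
\]
Consider sequences of forces $X=((f_j)_{j_0\le j<J},(R_j)_{j_0\le j\le J})$, with $R_J$ regular, and with the norm
\[
\|X\|=\max\Big\{\sup_j\mu_j^{\omega-\gamma/2}\|f_j\|_j,\ \sup_j\mu_j^{-1}\|R_j\|_j\Big\}.
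\]
For $j_0\le j\le J$ define
\[
\Phi_j=\Big(\nabla^r\Big[h-K_{j_0}f^h+\tilde S(f_{j_0}-f^h)+\sum_{j_0\le l<j}\Gamma_lf_l\Big],\ \sum_{l<j}\zeta_l\Big).
\]
If $\|X\|\le1$, then $\Phi_j$ is admissible at scale $j$, with $c_0$ independent of $j_0$. This follows from \eqref{eq:schauder} and \eqref{eq:Gamma}, because $a_0$ and the $a_\ell$ are positive and $(1+j_0)\mu_{j_0}^{\gamma/2}$ is bounded. In the same way, $\mu_j^{a_0}\Phi_j^0$ is a Lipschitz function of $X$.

Define $\mathcal M_JX=X'$ by
\[
f_j'=V_j[\Phi_j]+R_j,\qquad R_j'=\sum_{l=j}^JE_l(\Phi_l,R_l).
\]
Recall from Lemma~\ref{lem:scale} that $\|\cdot\|_j\lesssim\|\cdot\|_l$ for $j\le l$. So on the unit ball, \eqref{eq:P1} and \eqref{eq:P2} show that the $j$-th components of $X'$ contribute at most $A'\mu_j^{\gamma/2}$ to $\|X'\|$, and that $\mathcal M_J$ has Lipschitz constant $A'\mu_{j_0}^{\gamma/2}$.

Let $j_0$ be the least integer for which these quantities are at most $\frac12$ and the smallness required in Step 3 holds. Put $T=\min\{T_h,\mu_{j_0}^{2m}\}$. Then $T^{-1}\le A'$, and $\mathcal M_J$ has a unique fixed point $X^J$ in the unit ball whenever $J>j_0$.

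\emph{Step 3: the fixed point solves \eqref{eq:mild}.} Put $f_J=V_J[\Phi_J]+R_J$. At the fixed point we have $R_j-R_{j+1}=E_j(\Phi_j,R_j)=V_{j+1}[\Phi_{j+1}]-V_j[\Phi_j]$ for $j<J$. So all $f_j$ agree on $\mathcal T$ with the regular force $f=f_J$. The equation for $R_J$ reads $f=V[\Phi_J+(\nabla^rK_Jf,0)]$. Since $K_J+\sum_{j_0\le l<J}\Gamma_l=K_{j_0}$, this says
\[
f=V[(\nabla^ru_J,\xi_J)],\qquad\text{where }u_J:=h+(\tilde S+K_{j_0})(f-f^h).
\]

Next we show that $f=f^h$ for $t\le0$. Put $\Phi_j^h=(\nabla^r(h-K_jf^h),0)$, and let $X^h$ have the components $f_j=f^h$ and $R_j=f^h-\bar V_j[\Phi_j^h]$. By telescoping, $X^h$ is a fixed point of the map obtained from $\mathcal M_J$ by deleting the counterterms and the noise.

It lies in the unit ball. Indeed, $[f^h]_{\sigma,\mu_j}$ and $[R_j]_{\sigma,\mu_j}$ are $O(\mu_j^{\gamma-\omega})$, and
\[
R_j=\bar V\big[\Phi_j^h+\big(\nabla^rK_j(\bar V_j[\Phi_j^h]+R_j),0\big)\big]-\bar V_j[\Phi^h_j].
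\]
Expanding as in Step 1 gives $[R_j]_{\sigma,\mu_j}\lesssim\mu_j^\gamma[R_j]_{\sigma,\mu_j}+\mu_j^{1+\gamma}$. Hence $\|X^h\|\le1$ once $j_0$ exceeds a deterministic constant.

The elements of the unit ball that agree with $X^h$ for $t\le0$ thus form a non-empty closed set. This set is invariant under $\mathcal M_J$, because all kernels vanish for $t<t'$ and $V_j=\bar V_j$ for $t\le0$. So it contains $X^J$, and $f=f^h$ for $t\le0$.

It follows that $(\tilde S+K_{j_0})(f-f^h)=K(f-f^h)$ for $t\le T$. Therefore $u_J\in C^\sigma$ solves \eqref{eq:mild}, and hence \eqref{eq:renormalized}. The nonlinear terms are of lower order and $u_J-h$ vanishes for $t\le0$. So Theorem~\ref{thm:linear}(a) shows that $u_J$ is smooth. Applied to the difference of two solutions, it also gives uniqueness.

\emph{Step 4: convergence.} The limits in Proposition~\ref{prop:effective} satisfy \eqref{eq:flow} up to order $n_*$, and hence \eqref{eq:P1} and \eqref{eq:P2}. They define a contraction $\mathcal M_\infty$ on sequences indexed by all $j\ge j_0$. Let $X^\infty$ be its fixed point. As before, its components $f_j$ are all equal to one force $f^\infty$.

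Let $\tilde X^J$ be $X^J$ with the components $j\ge J$ replaced by zero. Then
\[
\|\tilde X^J-X^\infty\|\le2\|\tilde X^J-\mathcal M_\infty\tilde X^J\| .
\]
Fix $j_1<j_2<J$. The components $j\ge j_1$ contribute at most $A'\mu_{j_1}^{\gamma/2}$ to the right-hand side. In the components $j<j_1$, the terms $E_l$ with $l\ge j_2$ contribute at most $A'\mu_{j_2}/\mu_{j_1}$. The finitely many remaining terms tend to zero in probability, by Step 1. Letting $J$, $j_2$ and $j_1$ tend to infinity in this order, we get $\|\tilde X^J-X^\infty\|\to0$. In particular, the force $f=f^J$ satisfies $\|f^J-f^\infty\|_j\to0$ for each $j$.

For $\varphi\in C_c^\infty((0,T)\times\dom)$ we have
\[
(u_J-h)(\varphi)=(f^J-f^h)(K^*\varphi),\qquad\text{where }K^*\varphi=\int\varphi(z)\mathcal G(z,\cdot)\,dz .
\]
After a cut-off at negative times, $K^*\varphi$ belongs to $\mathcal T$. This follows from Theorem~\ref{thm:linear}(b), Lemma~\ref{lem:layers} and interior regularity. So $u_J\to u:=h+K(f^\infty-f^h)$ in $\mathcal D'$. Both $T$ and $u$ are defined from the limits in Proposition~\ref{prop:effective}, so they do not depend on the regularization.

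\emph{Step 5: regularity.} Constants may now depend on $j_0$ and $A$. Let $\varphi$ be as in the definition of $\mathscr C_T^s$, at a scale $j\ge j_0$. Coarser scales are reduced to this case by a partition of unity. Let $f$ be a force that vanishes for $t\le0$. For $t\le T$ we have
\[
Kf=\tilde Sf+\sum_{j_0\le l<j}\Gamma_lf+K_jf .
\]
On the support of $\varphi$ we have $K_j=K_j^\circ$. The transpose of $K_j^\circ$ satisfies \eqref{eq:schauder}, since $L^*$ is backward parabolic on $\R^{1+n}$. Together with \eqref{eq:Gamma}, this gives
\begin{equation}\label{eq:besov}
|(\nabla^rKf)(\varphi)|\lesssim\mu_j^D\sum_{l=j_0}^j\mu_l^{\omega-a_0}\|f\|_l .
\end{equation}

Apply this to $f^J-f^h$ for $j<J$. For $j\ge J$, use instead the bound $|\nabla^ru_J|\lesssim\mu_J^{\gamma/2-a_0}$, which follows from the formula $\nabla^ru_J=\Phi_J^0+\nabla^rK_Jf$. We find that $\nabla^ru_J$ is bounded in $\mathscr C_T^{\gamma/2-a_0}$, and the same holds for $\nabla^ru$. By \eqref{eq:besov} and Step 4, $\nabla^ru_J$ converges at every fixed scale. Hence it converges in $\mathscr C_T^{-a_0}$. This completes the proof of (iii).

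Finally, let $f^{\mathrm{lin}}$ be the sum of the limits $V_j^v[\Phi_j]$ over the monomials $v$ that do not contain $u$. It does not depend on $j$, and $Z=Kf^{\mathrm{lin}}$. Every other $\tau$ with $V_j^\tau\ne0$ contains a monomial with $u$, so that $\delta(\tau)-3\eta|\tau|\ge\gamma_0$. Now use $f^\infty=V_j[\Phi_j]+R_j$, the estimate \eqref{eq:P1}, and $\gamma_0<\delta_*\le\omega$. They give
\[
\|f^\infty-f^h-f^{\mathrm{lin}}\|_j\lesssim\mu_j^{\gamma_0-\omega}.
\]
Statement (iv) follows from \eqref{eq:besov}. \qed

\end{document}
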